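\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cor}{Cor}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\tphi}{\tilde\phi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Polynomial mixing for time changes of Heisenberg nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every nilflow on a Heisenberg nilmanifold of any dimension, every non-trivial smooth time change has polynomial decay of correlations. This answers a question of Avila, Forni and Ulcigrai. The classical Diophantine condition is not enough. In dimension three there is a nilflow of Roth type with a smooth time change that is mixing but has no polynomial rate. In dimension five there is a Diophantine nilflow with no weakly mixing smooth time change.
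\end{abstract}
\maketitle

\section{Introduction}

Consider the skew shift $(x,y)\mapsto(x+\omega,y+x)$ of the torus, with $\omega$ irrational, and suspend it with a smooth return time. Two points on a vertical circle keep their distance under the map. If the return time is constant they also keep it under the flow, which is then a \emph{Heisenberg nilflow}. This flow has a linear toral flow as a factor, so it is not mixing. If the return time is, say, $2+\sin2\pi y$, the two points follow the same parallel tracks as before but one of them falls behind. When the lag is large, the short segment joining them is stretched along a long piece of orbit, and it becomes equidistributed. The rate of mixing depends on how exceptional it is for the lag to be small.

Separation by a lag alone is called \emph{kinematic} by Artigue \cite{A}. In Section 4 of that paper he describes it, for suspensions, by the differences $T_n(x)-T_n(y)$ of accumulated return times. Over circle rotations he controls these differences with the identity
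\[
T_n(x_m)-T_n(x_0)=T_m(x_n)-T_m(x_0),
\]
where $(x_j)$ is an orbit. It says that moving a long orbit segment a little along itself changes its duration only through two short pieces at its ends. This is the idea that we take up here.

The stretching of transversal arcs is a classical source of mixing, used by Marcus \cite{Ma} for horocycle flows. Avila, Forni and Ulcigrai \cite{AFU} applied it to uniquely ergodic Heisenberg nilflows of dimension three. They found a dense class of smooth time changes in which every non-trivial one is mixing. They conjectured that correlations decay polynomially when the toral factor is Diophantine, see the introduction and Question (d) in \cite{AFU}. Their Questions (a) and (b) ask whether their theorem holds for all smooth time changes, and for two-step nilmanifolds with more generators.

Later, Avila, Forni, Ravotti and Ulcigrai \cite{AFRU} proved on every non-toral nilmanifold that the time changes in a dense class are either \emph{measurably} trivial or mixing, with no rate. To our knowledge the best rates are those of Forni and Kanigowski \cite{FK}. They hold in dimension three, for a generic set of time changes in a Sobolev space. The decay is polynomial for frequencies of bounded type, a set of measure zero. For almost every frequency the bound is $t^{-1/(1+\log^\delta t)}$, with $\delta>1/2$, which is slower than any power.

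We obtain a power of $t$ for almost every frequency, for every non-trivial smooth time change, and in every dimension. In \cite{FK} the set where the stretching is small is estimated through the analyticity of certain limit cocycles. We use instead the observation above. For a suitable pair of nearby points the lag changes along the flow only through its final end, so it is an approximate solution of a cohomological equation. The sublevel sets of such a solution lose a fixed proportion of their measure at each of about $\log t$ scales. The results are collected in Table \ref{tab}.

\begin{table}[h]
\begin{tabular}{|l|l|}
\hline
Nilflow & Non-trivial smooth time changes\\
\hline
Almost every one, any dimension & All are polynomially mixing\\
Every Diophantine one, dimension 3 & All are mixing\\
Some of Roth type, dimension 3 & Some are not polynomially mixing\\
Some Diophantine ones, dimension 5 & None is weakly mixing\\
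\hline
\end{tabular}
\medskip
\caption{Arithmetic conditions and mixing}\label{tab}
\end{table}

The contents of the sections are the following.

Section \ref{secNil}. We give the definitions and the upper bounds for ergodic integrals that we need.

Section \ref{secLag}. We study the lag, and we bound correlations by the measure of the set where it is small.

Section \ref{secPoly}. We prove the main result, Theorem \ref{main}, which is the first line of the table. The second line is Theorem \ref{mix3}.

Section \ref{secSlow}. We construct the example of the third line, Theorem \ref{slow}. Thus, in the class of all smooth time changes, the conjecture of \cite{AFU} is true under a condition of full measure and false under the classical Diophantine condition.

Section \ref{secFive}. We construct the example of the last line, Theorem \ref{five}. It gives a negative answer to Question (b) of \cite{AFU}, and it shows that the mixing alternative of \cite{AFRU} can be empty.

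\section{Heisenberg nilflows}\label{secNil}

We write $e(s)=e^{2\pi is}$, and $\|s\|$ for the distance from $s$ to $\Z$. Smooth means $C^\infty$, and $a\lesssim b$ means $a=O(b)$.

\subsection{Nilflows and time changes}

Let $B$ be a non-degenerate skew-symmetric form on $\R^{2d}$ that is integral on $\Z^{2d}$. The Heisenberg group $G$ has Lie algebra $\R^{2d}\oplus\R Z$, where $Z$ is central and $[v,v']=B(v,v')Z$. Let $Q$ be an integral quadratic form on $\Z^{2d}$ with $Q(v+v')\equiv Q(v)+Q(v')+B(v,v')$ modulo 2. Define
\[
\Gamma=\{\exp(v+sZ):v\in\Z^{2d},\ s\in Q(v)/2+\Z\},\qquad M=G/\Gamma .
\]
Up to isomorphism, every compact Heisenberg nilmanifold has this form. Denote by $\mu$ its Haar probability measure and by $x\mapsto\bar x$ the projection to $\T^{2d}$. An element $\xi$ of the Lie algebra acts on functions by $\xi f(x)=\frac d{ds}f(\exp(s\xi)x)|_{s=0}$.

A non-zero $X\in\R^{2d}$ defines the \emph{nilflow} $\phi_t(x)=\exp(tX)x$. Adding a multiple of $Z$ to $X$ only conjugates the flow by a translation. The flow is minimal if and only if the coordinates of $X$ are rationally independent \cite{AGH}. We say that $X$ is \emph{Diophantine} if there are $c,C>0$ such that $|z\cdot X|\geq c|z|^{-C}$ for all $z\in\Z^{2d}\setminus\{0\}$. Put $S_Tf=\int_0^Tf\circ\phi_r\,dr$.

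Let $\alpha>0$ be smooth, normalized by $\int\alpha\,d\mu=1$. The \emph{time change} $\tphi$ is the flow of $V=X/\alpha$. It preserves $\nu=\alpha\mu$, and
\[
\tphi_t(x)=\phi_{\tau_t(x)}(x),\qquad\hbox{where }S_{\tau_t(x)}\alpha(x)=t .
\]
Its correlations are $\Cor_t(F,F')=\int(F\circ\tphi_t)F'\,d\nu-\int F\,d\nu\int F'\,d\nu$.

\begin{df}
The time change is \emph{trivial} if $\alpha-1=Xu$ for a smooth function $u$. It is \emph{measurably trivial} if there is a measurable $u$ such that, for each $t$, $S_t\alpha-t=u\circ\phi_t-u$ almost everywhere.
\end{df}

A measurably trivial time change is measurably isomorphic to $\phi$, see \cite[Section 2.3]{AFU}. Hence it is not weakly mixing.

A \emph{frame} is a symplectic basis $X,W,Y_1,\dots,Y_{2d-2}$ of $\R^{2d}$, ordered so that $B(X,W)=1$ and the $Y_j$ are $B$-orthogonal to $X$ and $W$. Given a frame, let $\psi$ and $\zeta$ be the flows of $W$ and $Z$. Then
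\begin{equation}\label{comm}
\phi_r\psi_w=\zeta_{rw}\psi_w\phi_r,\qquad W(f\circ\phi_r)=(Wf+rZf)\circ\phi_r .
\end{equation}

\subsection{Ergodic integrals}

If $X$ is Diophantine then there is $\gamma\in(0,1/2]$ such that
\begin{equation}\label{equi}
\sup_M\Big|S_Tf-T\int f\,d\mu\Big|\lesssim\|f\|_{\rm Lip}\,T^{1-\gamma}\qquad(T\geq1).
\end{equation}
This follows from \cite[Theorem 2.9]{GT}. That theorem says that if $a\in G$, $0<\delta<1/2$, and the average of some $f$ over $(a^nx)_{n\leq N}$ differs from $\int f\,d\mu$ by more than $\delta\|f\|_{\rm Lip}$, then $\|z\cdot\bar a\|\leq\delta^{-C}/N$ for some integer vector with $0<|z|\leq\delta^{-C}$. Taking $a=\exp(TX/N)$ and $N\to\infty$ we get $T|z\cdot X|\leq\delta^{-C}$, and hence (\ref{equi}).

Let $\E_k$ be the space of smooth functions with $f\circ\zeta_s=e(ks)f$. Let $\E$ be the space of smooth functions with zero mean on each orbit of $\zeta$. Every smooth $f$ is a rapidly convergent sum of components $f_k\in\E_k$, and $Z$ is invertible on $\E$. Writing $f=Z(Z^{-1}f)$ in (\ref{comm}) and integrating by parts three times we obtain
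\begin{equation}\label{decay}
|\langle f\circ\phi_r,f'\rangle|\lesssim(1+|r|)^{-3}\qquad(f,f'\in\E).
\end{equation}
The constant depends on finitely many derivatives of $f,f'$, and it is locally uniform in the frame. So $\Var(f)=\int_\R\langle f\circ\phi_r,f\rangle\,dr$ is continuous in $f\in\E$ and in $X$, and
\begin{equation}\label{var}
\Var(f)=\sum_k\Var(f_k),\qquad \|S_mf\|_2^2=m\Var(f)+O(1).
\end{equation}
The next lemma belongs to the theory of Flaminio and Forni \cite{FF2}.

\begin{lem}\label{cob}
If $X$ is Diophantine, the time change is non-trivial if and only if $\Var(Z\alpha)>0$. For every $X$ there is $f\in\E_1$ with $\Var(f)>0$.
\end{lem}

\begin{proof}
If $\alpha-1=Xu$ with $u$ smooth, then $S_m(Z\alpha)$ is bounded and $\Var(Z\alpha)=0$. Conversely, assume that $\Var(Z\alpha)=0$. By (\ref{var}), $f=\alpha-\alpha_0$ has $\Var(f)=0$. By the Stone--von Neumann theorem, the closure of $\E$ in $L^2$ is a sum of copies of $L^2(\R^d)$. In each copy $Z=2\pi ik$, $X=\partial/\partial y_1$, and each other vector of the frame is a partial derivative or the multiplication by $\pm2\pi ik$ times a coordinate. Smooth functions correspond to families of Schwartz functions whose seminorms, multiplied by any power of $k$, are square summable.

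In this model $\Var(f)$ is the sum of $\|\int f\,dy_1\|^2_{L^2(\R^{d-1})}$ over the copies. So all these integrals vanish, and the primitives in $y_1$ form a family of the same kind. Thus $f=Xu$ with $u$ smooth. The same holds for $\alpha_0-1$, by Fourier series on $\T^{2d}$.

For the last claim take $0\neq f\in\E_1$. By (\ref{comm}), the function $w\mapsto\Var(f\circ\psi_w)$ is the Fourier transform of $r\mapsto\langle f\circ\phi_r,f\rangle$, so it is not identically zero.
\end{proof}

\subsection{Scales}

For $h>0$ define
\[
\Big|aX+bW+\sum y_jY_j+sZ\Big|_h=\max\{|a|/h,\ h|b|,\ |y_j|,\ |s|\}.
\]
Notice that $|\xi|_h\leq\max\{h/m,m/h\}\,|\xi|_m$. Let $\ell(h)$ be the minimum of $1$ and of the numbers $|v|_h$ with $v\in\Z^{2d}\setminus\{0\}$. For a smooth $\beta$ with compact support put
\[
I_h[\beta,f]=\int\beta(r/h)\,f\circ\phi_r\,dr .
\]
We estimate it with a renormalized Sobolev inequality, following \cite{FF1,CF}.

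\begin{lem}\label{window}
Let $f\in\E$, $h\geq1$, $j\geq0$ and $|\xi_1|_h,\dots,|\xi_j|_h\leq1$. Then $F=\xi_1\cdots\xi_jI_h[\beta,f]$ satisfies
\[
\sup|F|\lesssim h\|f\|_{C^j}\qquad\hbox{and}\qquad\sup|F|\lesssim h^{1/2}\ell(h)^{-d}.
\]
For each $j$ the constants are uniform for $\beta$ in a bounded set with fixed support, $f$ in a bounded subset of $\E$, and the frame in a compact set. The first constant does not depend on $f$.
\end{lem}

\begin{proof}
The fields $Y_j$ and $Z$ commute with $\phi$, and
\[
hX\,I_h[\beta,f]=-I_h[\beta',f],\qquad h^{-1}W\,I_h[\beta,f]=h^{-1}I_h[\beta,Wf]+I_h[r\beta,Zf].
\]
So $F$ is a bounded combination of integrals of the same form. This gives the first bound. By (\ref{decay}) it also shows that $F$ and its derivatives along $hX,W/h,Y_j,Z$ have $L^2$ norm $O(h^{1/2})$.

The brackets of these fields do not depend on $h$. Hence the Sobolev inequality for $\xi\mapsto F(\exp(\xi)x)$ on the cube $|\xi|_h\leq1$ holds with a uniform constant. The map $\xi\mapsto\exp(\xi)x$ on this cube has multiplicity $\lesssim\#\{v\in\Z^{2d}:|v|_h\leq2\}\lesssim\ell(h)^{-2d}$. The second bound follows.
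\end{proof}

We call $h$ \emph{dyadic} if $h=2^i$ with $i\geq0$. As in \cite{CM}, take a smooth dyadic partition of unity at both ends of $[0,b]$. It writes the indicator of this interval as a sum of translated bumps, a bounded number for each dyadic $h\leq b$, plus a function of bounded integral. Therefore
\begin{equation}\label{dyadic}
S_bf=O(1)+\sum I_h[\beta,f]\circ\phi_{r},
\end{equation}
with a bounded number of terms $(\beta,r)$ for each dyadic $h\leq b$, and with $\beta$ in a fixed bounded set.

\section{Kinematic separation}\label{secLag}

In this section $X$ is Diophantine and the time change is non-trivial. Put
\[
f^\sigma=\frac{\alpha\circ\zeta_\sigma-\alpha}\sigma .
\]
These functions converge to $Z\alpha$ in $\E$ as $\sigma\to0$. By Lemma \ref{cob} we can fix $\sigma_0\in(0,1]$ and $c_0>0$ such that the $f^\sigma$ with $0<\sigma\leq\sigma_0$ form a bounded subset of $\E$, and $\Var(f^\sigma)\geq8c_0^2$. The estimates for $f^\sigma$ below are uniform in this range.

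\subsection{The lag}

The points $x$ and $\psi_{\sigma/t}x$ stay at distance $O(\sigma)$ under the nilflow during a time $O(t)$. Their \emph{lag} is
\[
\Delta_t(x,\sigma)=S_\tau\alpha(\psi_{\sigma/t}x)-S_\tau\alpha(x),\qquad\tau=\tau_t(x).
\]

\begin{df}
A measurable $\Psi\colon M\to\R$ is a \emph{$T$-primitive} of $f$ if $|\Psi\circ\phi_b-\Psi-S_bf|\leq1$ on $M$ for all $b\in[0,T]$. We denote by $\PP(T,\lambda)$ the supremum of $\mu\{|\Psi|\leq\lambda\}$ over all $\sigma\in(0,\sigma_0]$ and all $T$-primitives $\Psi$ of $f^\sigma$.
\end{df}

\begin{lem}\label{lag}
Let $t$ be large, $T=t^{\gamma/2}$ and $0<\sigma\leq\sigma_0$. Then $\Psi(y)=\sigma^{-1}\Delta_t(\tphi_{-t}y,\sigma)$ is a $T$-primitive of $f^\sigma$.
\end{lem}

\begin{proof}
Let $y=\tphi_tx=\phi_\tau x$, $w=\sigma/t$ and $b\in[0,T]$. By (\ref{equi}), $\tau=t+O(t^{1-\gamma})$. We have $\tphi_{-t}\phi_by=\phi_ax$ with $0\leq a\lesssim T$, and $\tau_t(\phi_ax)=\tau+b-a$. By (\ref{comm}),
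\[
\Delta_t(\phi_ax,\sigma)=\int_a^{\tau+b}\big[\alpha(\zeta_{-aw}\phi_r\psi_wx)-\alpha(\phi_rx)\big]\,dr .
\]
The function $\alpha\circ\zeta_{-aw}-\alpha$ has mean zero and Lipschitz norm $O(aw)$. So by (\ref{equi}) we can delete $\zeta_{-aw}$ with an error $O(\sigma Tt^{-\gamma})$. The integrand becomes
\[
\alpha(\zeta_{rw}\psi_w\phi_rx)-\alpha(\phi_rx).
\]
Its integral over $[0,\tau]$ is $\Delta_t(x,\sigma)$. On $[0,a]$ it is $O(\sigma T/t)$. On $[\tau,\tau+b]$ we have $rw=\sigma+O(\sigma t^{-\gamma})$, so there it equals $\sigma f^\sigma(\phi_rx)+O(\sigma t^{-\gamma})$. Hence
\[
\Psi(\phi_by)-\Psi(y)-S_bf^\sigma(y)=O(Tt^{-\gamma}+T^2/t),
\]
which tends to zero.
\end{proof}

\subsection{From the lag to mixing}

We recall the inequalities of Markov and Remez. Let $P$ be a real polynomial of degree at most $J$ with $\max_{[0,\eta]}|P|=A$. Then $|P'|\leq C_JA/\eta$ on $[0,\eta]$, and the subset of $[0,\eta]$ where $|P|\leq\epsilon A$ has measure at most $C_J\epsilon^{1/J}\eta$.

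\begin{lem}\label{arc}
For each $\kappa>0$ there is $c>0$ with the following property. Let $t$ be large, $\eta=t^{-\kappa}$ and $|\Delta_t(x,\eta)|\geq1/\eta$. If $\int F\,d\nu=0$ then
\[
\Big|\frac1\eta\int_0^\eta F(\tphi_t\psi_{\sigma/t}x)\,d\sigma\Big|\lesssim t^{-c}\|F\|_{C^1}.
\]
\end{lem}

\begin{proof}
Put $H(\sigma,r)=S_r\alpha(\psi_{\sigma/t}x)$. By (\ref{comm}), for $0\leq r\lesssim t$ and each $j$ we have $\partial_\sigma^j\partial_rH=O(1)$ and $\partial_\sigma^jH=O(t)$. Define $\tau(\sigma)$ by $H(\sigma,\tau(\sigma))=t$, and let
\[
a(\sigma)=\partial_\sigma H(\sigma,\tau(\sigma)),\qquad g(\sigma)=\partial_\sigma H(\sigma,\tau(0)),\qquad A=\max_{[0,\eta]}|g|.
\]
The curve $y(\sigma)=\tphi_t\psi_{\sigma/t}x$ has velocity $\tau'X+(W+\tau Z)/t$, and $\tau'=-a/\alpha(y)$. So
\begin{equation}\label{velocity}
y'=-aV+O(1).
\end{equation}

Since $\int_0^\eta g=\Delta_t(x,\eta)$, we have $A\geq\eta^{-2}$. Also $|\tau(\sigma)-\tau(0)|\lesssim|H(\sigma,\tau(0))-t|\leq A\eta$. Hence $a=g+O(A\eta)$ and $a'=g'+O(A)$. Fix an integer $J\geq1/\kappa$. Then $g$ differs from its Taylor polynomial of degree $J$ by $O(t\eta^J)=O(1)$ in $C^1[0,\eta]$. With $\epsilon=\eta^{1/5}$, the inequalities of Markov and Remez give
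\begin{equation}\label{remez}
|a'|\lesssim A/\eta,\qquad|\{\sigma\in[0,\eta]:|a(\sigma)|\leq2\epsilon A\}|\lesssim\epsilon^{1/J}\eta .
\end{equation}

Assume that $\|F\|_{C^1}=1$. Put $L=1/\epsilon$ and $U=-\int_0^L(1-r/L)(\alpha F)\circ\phi_r\,dr$. Then $\|U\|_{C^1}\lesssim L^2$ and $XU=\alpha F-S_L(\alpha F)/L$. By (\ref{equi}), $F=VU+O(L^{-\gamma})$.

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. By (\ref{remez}), inserting the factor $\chi(a/\epsilon A)$ changes the average in the statement by $O(\epsilon^{1/J})$. By (\ref{velocity}),
\[
\chi\Big(\frac a{\epsilon A}\Big)VU(y)=-\frac1a\chi\Big(\frac a{\epsilon A}\Big)\frac d{d\sigma}U(y)+O\Big(\frac{L^2}{\epsilon A}\Big).
\]
Integrating by parts and using the bound for $a'$, the average of this over $[0,\eta]$ is $O(L^2/(\epsilon^2A\eta))=O(\eta^{1/5})$. The total is $O(\epsilon^{1/J}+\epsilon^\gamma+\eta^{1/5})$.
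\end{proof}

\begin{prop}\label{reduction}
There is $C>0$ such that for each $\kappa>0$ there are $c,C_\kappa>0$ with
\[
|\Cor_t(F,F')|\leq\big(C_\kappa t^{-c}+C\,\PP(T,T^\kappa)\big)\|F\|_{C^1}\|F'\|_{C^1}
\]
for all large $t$, where $T=t^{\gamma/2}$.
\end{prop}

\begin{proof}
We can assume that $\int F\,d\nu=0$ and that both norms are at most 1. Let $\eta=T^{-\kappa/2}$. As $\psi$ preserves $\mu$,
\[
\Cor_t(F,F')=\int_M\Big(\frac1\eta\int_0^\eta F(\tphi_t\psi_{\sigma/t}x)\,d\sigma\Big)F'(x)\,d\nu(x)+O(1/t).
\]
Take $\Psi$ from Lemma \ref{lag} with $\sigma=\eta$. Lemma \ref{arc} applies to $x$ unless $|\Psi(\tphi_tx)|<\eta^{-2}=T^\kappa$. Since $\tphi_t$ preserves $\nu$, these exceptional points have $\nu$-measure at most $(\max\alpha)\PP(T,T^\kappa)$.
\end{proof}

\subsection{Sublevel sets of a primitive}

The following lemma is our only tool to estimate $\PP$.

\begin{lem}\label{growth}
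Let $\Psi$ be a $T$-primitive of $f$. Suppose that $m+N\leq T$, $\lambda\geq1$ and $|S_bf|\leq R$ for all $b\in[0,m+N]$. Suppose also that for every $x\in M$
\[
|\{r\in[0,N]:|S_mf(\phi_rx)|>3\lambda\}|\geq pN .
\]
Then $\mu\{|\Psi|\leq\lambda+R+1\}\geq(1+p/2)\,\mu\{|\Psi|\leq\lambda\}$.
\end{lem}

\begin{proof}
Let $A=\{|\Psi|\leq\lambda\}$ and $A'=\{\lambda<|\Psi|\leq\lambda+R+1\}$. If $x\in A$ and $r\in[0,N]$, then $\phi_rx$ and $\phi_{r+m}x$ are in $A\cup A'$. If both are in $A$ then $|S_mf(\phi_rx)|\leq2\lambda+1\leq3\lambda$. Therefore, for $x\in A$,
\[
\int_0^N\big[1_{A'}(\phi_rx)+1_{A'}(\phi_{r+m}x)\big]\,dr\geq pN .
\]
Integrating over $A$ we get $2\mu(A')\geq p\,\mu(A)$.
\end{proof}

\section{Polynomial mixing}\label{secPoly}

\subsection{Regular nilflows}

\begin{df}
Fix a frame. A dyadic scale $m$ is \emph{$K$-tame} if $\ell(h)^{-d}\leq K(m/h)^{1/4}$ for all dyadic $h\leq m$. It is \emph{$(\delta,L)$-dense} if for all $x,y\in M$ there are $r\in[0,Lm]$ and $\xi$ with $|\xi|_m\leq\delta$ such that $\phi_rx=\exp(\xi)y$.

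We say that $X$ is \emph{regular} if it is Diophantine and there are a frame starting with $X$ and a number $K$ with the following property. For each $\delta>0$ there is $L$ such that the set of $j\in\N$ for which $2^j$ is $K$-tame and $(\delta,L)$-dense has positive lower density.
\end{df}

\begin{prop}\label{ae}
Lebesgue almost every $X\in\R^{2d}$ is regular.
\end{prop}

\begin{proof}
The integer matrices that preserve $B$ and are congruent to the identity modulo 2 preserve $\Gamma$. They form an arithmetic lattice in the symplectic group of $B$, which acts simply transitively on frames. So the space $\mathcal M$ of frames modulo this lattice has finite Haar measure. This measure is preserved by
\[
\rho(X,W,Y_1,\dots)=(2X,W/2,Y_1,\dots).
\]
The scale $2^j$ of a frame is the scale 1 of its image by $\rho^j$.

Consider $\ell=\ell(1)$ as a function on $\mathcal M$. The function $\log\ell\circ\rho^{-1}-\log\ell$ is bounded. By Birkhoff's theorem $i^{-1}\log\ell\circ\rho^{-i}$ converges almost everywhere. The limit is zero because the sequence tends to zero in measure. Hence
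\[
K^*=\sup_{i\geq0}2^{-i/4}(\ell\circ\rho^{-i})^{-d}
\]
is finite almost everywhere. Let $L^*_\delta$ be the least integer $L$ for which the scale 1 is $(\delta,L)$-dense. It is finite when the flow is minimal, so almost everywhere.

For an almost everywhere finite function, the frequency with which a typical orbit visits the set where the function is at most $K$ tends to 1 as $K\to\infty$. So for almost every frame there is $K$ such that $K^*\circ\rho^j\leq K$ on a set of $j$ of density greater than $1/2$. Likewise, for each $\delta=1/n$ there is $L$ such that $L^*_\delta\circ\rho^j\leq L$ on a set of density greater than $1/2$. These two sets intersect with positive lower density. Finally, the map from a frame to its first vector is a submersion onto $\R^{2d}\setminus\{0\}$, and almost every $X$ is Diophantine.
\end{proof}

\begin{rmk}
If $d=1$ and the slope of $X$ has bounded type, then $X$ is regular. Indeed, the forward $\rho$-orbit of its frame has compact closure in $\mathcal M$. All the flows in this closure are minimal, because a rational slope gives a divergent orbit. By compactness every dyadic scale is $K$-tame and $(\delta,L(\delta))$-dense.
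\end{rmk}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $M$ be a compact Heisenberg nilmanifold and let $X$ be regular, which holds for almost every $X$. For every non-trivial smooth time change there are $c,C>0$ such that
\[
|\Cor_t(F,F')|\leq C\,t^{-c}\,\|F\|_{C^1}\|F'\|_{C^1}
\]
for all $t\geq1$ and all $F,F'\in C^1(M)$.
\end{thm}

\begin{proof}
By Proposition \ref{reduction} it is enough to find $\kappa,c>0$ with $\PP(T,T^\kappa)\lesssim T^{-c}$. Let $f=f^\sigma$ and let $\Psi$ be a $T$-primitive of $f$.

Suppose that $m$ is $K$-tame. By (\ref{dyadic}) and Lemma \ref{window},
\begin{equation}\label{holder}
|S_bf|\lesssim m^{1/2}(b/m)^{1/4}\qquad(0\leq b\leq m).
\end{equation}
The same bound holds for $Wf$, $Y_jf$ and $Zf$. So the derivatives of $S_mf$ along $Y_j$ and $Z$ are $O(m^{1/2})$. Its derivative along $W/m$ is $m^{-1}\int_0^m(Wf+rZf)\circ\phi_r\,dr$, which is $O(m^{1/2})$ by an integration by parts. Along the flow we have $S_mf\circ\phi_b-S_mf=S_bf\circ\phi_m-S_bf$, and (\ref{holder}) applies. Together these bounds give
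\begin{equation}\label{modulus}
|S_mf(\exp(\xi)y)-S_mf(y)|\lesssim m^{1/2}|\xi|_m^{1/4}\qquad(|\xi|_m\leq1).
\end{equation}
Fix $\delta\in(0,1)$, independent of $m$, so that the left side is less than $c_0m^{1/2}/2$ whenever $|\xi|_m\leq\delta$. Take $L$ from the definition of regularity. Call $m$ \emph{good} if it is $K$-tame and $(\delta,L)$-dense.

Let $m$ be good and large, with $(L+2)m\leq T$. By (\ref{var}) there is $y$ with $|S_mf(y)|\geq2c_0m^{1/2}$. Every orbit reaches a point $\exp(\xi)y$ with $|\xi|_m\leq\delta$ within time $Lm$. Applying (\ref{modulus}) twice, $|S_mf|>c_0m^{1/2}$ during the next $\delta m$ units of time. So Lemma \ref{growth} applies with
\[
\lambda_m=c_0m^{1/2}/3,\qquad N=(L+1)m,\qquad p=\delta/(L+1),
\]
and with $R\lesssim m^{1/2}$ by (\ref{holder}). We obtain $C_1$, independent of $m$, such that
\begin{equation}\label{step}
\mu\{|\Psi|\leq C_1\lambda_m\}\geq(1+p/2)\,\mu\{|\Psi|\leq\lambda_m\}.
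\end{equation}

There is $c_1>0$ such that, for large $n$, at least $c_1n$ of the scales $2^j$ with $j\leq n$ are good. Put $\kappa=c_1/4$. Then at least $\frac12c_1\log_2T-O(1)$ good scales satisfy $\lambda_m\geq T^\kappa$ and $(L+2)m\leq T$. Among them we can choose $m_1<\dots<m_n$ with $\lambda_{m_{i+1}}\geq C_1\lambda_{m_i}$ and $n\gtrsim\log T$. Applying (\ref{step}) to each one gives
\[
\mu\{|\Psi|\leq T^\kappa\}\leq(1+p/2)^{-n}\leq T^{-c}.\qedhere
\]
\end{proof}

\subsection{Diophantine nilflows in dimension three}

Let $d=1$. After a constant rescaling of time, $X=(1,\omega)$ and we take $W$ parallel to $(0,1)$. Let $p_n/q_n$ be the convergents of $\omega$.

\begin{thm}\label{mix3}
If $d=1$ and $X$ is Diophantine, then every non-trivial smooth time change is mixing.
\end{thm}

\begin{proof}
Let $f=f^\sigma$, let $\Psi$ be a $T$-primitive of $f$, and let $m=q_n$ be large. A non-zero integer vector $(q,q')$ with $|q|<m$ has $|q'-q\omega|\geq1/(2m)$. So $\ell(m)\gtrsim1$, and $\ell(h)\gtrsim h/m$ for $h\leq m$. The terms of scale $h$ in (\ref{dyadic}) are then $O(h^{1/2})$ in $L^2$ and $O(h^{1/2}m/h)$ in $L^\infty$. Hence they are $O(m^{1/2}(h/m)^{1/6})$ in $L^3$, and $\|S_mf\|_3\lesssim m^{1/2}$.

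Put $g=m^{-1/2}|S_mf|$ and $N=m^{4/\gamma}$. The Lipschitz norms of $g^2$ and $g^3$ are $O(m^3)$. By (\ref{equi}) and (\ref{var}), on every orbit segment of length $N$ the average of $g^2$ is at least $4c_0^2$, and that of $g^3$ is $O(1)$. By H\"older's inequality, $g>c_0$ on a proportion $p>0$ of the segment, with $p$ independent of $m$. Lemma \ref{growth}, with $R\lesssim N$, gives
\[
\mu\{|\Psi|\leq m^{5/\gamma}\}\geq(1+p/2)\,\mu\{|\Psi|\leq m^{1/3}\}\qquad\hbox{if }m^{5/\gamma}\leq T.
\]

Since $X$ is Diophantine, $\log q_{n+1}\lesssim\log q_n$. So there is $C_2>1$ such that $\mu\{|\Psi|\leq\lambda^{C_2}\}\geq(1+p/2)\mu\{|\Psi|\leq\lambda\}$ for all large $\lambda$ with $\lambda^{C_2}\leq T$. For $\kappa=C_2^{-j}$ we get $\PP(T,T^\kappa)\leq(1+p/2)^{-j}$ for large $T$. As $j$ is arbitrary, Proposition \ref{reduction} shows that the correlations of $C^1$ functions tend to zero.
\end{proof}

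\begin{question}
The exponent $c$ in Theorem \ref{main} depends on the time change. Can it be chosen independently of it? Does the theorem hold for nilmanifolds of higher step?
\end{question}

\section{Slow mixing}\label{secSlow}

In this section we show that polynomial mixing can fail when the denominators $q_n$ are sparse. The plan is to construct an approximate solution of the cohomological equation that is small on a large set.

\subsection{Truncated primitives and short vectors}

Here $d$ is arbitrary. Fix a smooth $\beta_0$ on $[0,\infty)$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. From now on $\beta(r)=\beta_0(r)-\beta_0(2r)$, which is supported in $[1/2,2]$. For $f\in\E$ and dyadic $T$ define
\begin{equation}\label{trunc}
u_T[f]=-\int_0^\infty\beta_0(r/T)f\circ\phi_r\,dr=u_1[f]-\sum_{h=2,4,\dots,T}I_h[\beta,f].
\end{equation}
If $X$ is Diophantine, integration by parts and (\ref{equi}) give
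\begin{equation}\label{almost}
Xu_T[f]=f+\frac1T\int_0^\infty\beta_0'(r/T)f\circ\phi_r\,dr=f+O(T^{-\gamma}).
\end{equation}

\begin{lem}\label{short}
For $v\in\Z^{2d}$ put $\theta_v(x)=Q(v)/2+B(v,\bar x)\in\R/\Z$. If $F\in\E_k$ and $J\in\N$, then
\[
|e(k\theta_v(x))-1|^J\,|F(x)|\leq\sup|v^JF|\qquad\hbox{for all }x\in M.
\]
\end{lem}

\begin{proof}
The definition of $\Gamma$ gives $\exp(v)x=\zeta_{\theta_v(x)}x$. So the left side is the modulus of the $J$-th difference, with step 1, of $s\mapsto F(\exp(sv)x)$ at $s=0$.
\end{proof}

\subsection{Dilations}

In the rest of the section $d=1$, $B$ is the determinant and $Q(a,b)=a^2+ab+b^2$. Then $M$ is isomorphic to the standard Heisenberg nilmanifold. Let $o\in M$ be the identity coset. The reason for this choice of $Q$ is that $\theta_v(o)=1/2$ for every primitive $v$. It corresponds to the odd characteristic in the classical theory of theta functions.

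We use the frame $X=(1,\omega)$, $W=(0,1)$, with $\omega\in(0,1)$ irrational. For $l\in\N$ the automorphism $D_l(v+sZ)=lv+l^2sZ$ sends $\Gamma$ into itself. It induces a map $D_l$ of $M$ that preserves $\mu$, fixes $o$ and satisfies $D_l\phi_t=\phi_{lt}D_l$. Define numbers $a_i$ by
\[
\sum_{i\geq0}a_iz^i=\prod_{j\geq0}(1-2^{-j}z).
\]
This function is entire, so $a_i$ decays faster than any exponential. Also $a_0=1$ and
\begin{equation}\label{rich}
\sum_ia_i2^{ij}=0\qquad\hbox{for all integers }j\geq0.
\end{equation}
Weights with this kind of cancellation are those of Richardson extrapolation. Fix $g\in\E_1$ and put
\[
f=\sum_ia_i2^i\,g\circ D_{2^i},\qquad U_T=\sum_ia_i\,u_T[g]\circ D_{2^i}.
\]
Both series converge in $C^\infty$. The $i$-th term of $f$ is in $\E_{4^i}$, and $f$ does not depend on $\omega$. If $X$ is Diophantine, (\ref{almost}) gives
\begin{equation}\label{almost2}
XU_T=f+O(T^{-\gamma}).
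\end{equation}

We will use the theorem on small fractional parts of squares, see \cite{S} or \cite[Proposition A.2]{GT2}. For each $n$ there is $C$ such that, given $s_1,\dots,s_n\in\R$ and $0<\delta<1/2$, some integer $1\leq l\leq\delta^{-C}$ satisfies $\|l^2s_i\|\leq\delta$ for all $i$.

\begin{prop}\label{flat}
For all $k\in\N$ and $\epsilon\in(0,1)$ there is $T_0(k,\epsilon)$, independent of $\omega$, with the following property. If $T\geq T_0$ is dyadic and at most $k$ denominators $q_n$ lie in $[T^\epsilon,T]$, then
\[
\mu\{|U_T|\leq T^{2\epsilon}\}\geq T^{-\epsilon}.
\]
\end{prop}

\begin{proof}
Write $I_h=I_h[\beta,g]$. The constants below do not depend on $\omega$. The term $u_1[g]$ and the terms with $h\leq T^\epsilon$ in (\ref{trunc}) contribute $O(T^\epsilon)$ to $U_T$. Assign each remaining $h$ to the \emph{level} $n$ such that $\sqrt{q_{n-1}q_n}\leq h<\sqrt{q_nq_{n+1}}$, with the usual convention $q_{-1}=0$, $p_{-1}=1$. At most $k+2$ levels occur.

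\emph{Step 1: smoothness near $o$.} Let $h$ have level $n$. Put $m=q_n$ and $\Lambda=\max\{h/m,m/h\}$. The vectors $v_i=(q_i,p_i)$ satisfy $|v_i|_h\leq\max\{q_i/h,\,h/q_{i+1}\}$. So $v_{n-1},v_n$ is a basis of $\Z^2$ with $|v_{n-1}|_m,|v_n|_m\leq1$, and one of the two, call it $v$, has $|v|_h\leq1/\Lambda$. As in the proof of Theorem \ref{mix3}, $\ell(m)\gtrsim1$, so $\ell(h)\gtrsim1/\Lambda$.

Let $x=\exp(\xi)o$ with $|\xi|_m\leq1/8$. Then $\theta_v(x)$ is within $1/4$ of $1/2$, so $|e(\theta_v(x))-1|\geq1$. Suppose that $|\xi_1|_m,\dots,|\xi_j|_m\leq1$. Apply Lemma \ref{short} to $F=\xi_1\cdots\xi_jI_h\in\E_1$ with $j+1$ differences, and then Lemma \ref{window}. We get
\[
|\xi_1\cdots\xi_jI_h(x)|\lesssim h^{1/2}\Lambda\cdot\Lambda^j\cdot\Lambda^{-(j+1)}\leq h .
\]

\emph{Step 2: cancellation.} Fix $J$ and let $P(\xi)=\sum_{j<J}(\xi^jI_h)(o)/j!$, a polynomial in $\xi$. Then
\[
|I_h(\exp(\xi)o)-P(\xi)|\lesssim h\,|\xi|_m^J\qquad\hbox{for all }\xi .
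\]
For $|\xi|_m\leq1/8$ this is Taylor's formula with Step 1. For larger $\xi$ it holds because $|I_h|\lesssim h$ and $|P(\xi)|\lesssim h|\xi|_m^J$. Now $P(D_{2^i}\xi)$ is a polynomial in $2^i$, and $|D_{2^i}\xi|_m\leq4^i|\xi|_m$. By (\ref{rich}),
\[
\Big|\sum_ia_iI_h(D_{2^i}(\exp(\xi)o))\Big|\lesssim h|\xi|_m^J\sum_i|a_i|4^{iJ}\lesssim h|\xi|_m^J .
\]
Put $\delta=T^{-1/J}$. Let $A$ be the set of points that, for each level $n$ that occurs, can be written as $\exp(\xi)o$ with $|\xi|_{q_n}\leq\delta$. Summing over $h$ we find $|U_T|\lesssim T^\epsilon+T\delta^J\lesssim T^\epsilon$ on $A$.

\emph{Step 3: the measure of $A$.} Let $L=\delta^{-C}$, with $C$ the constant for $k+2$ squares. Let $A'$ be the set of $x$ with $\|B(v_{n-1},\bar x)\|,\|B(v_n,\bar x)\|\leq\delta/(2L)$ for all the levels $n$. These are conditions on at most $2k+4$ characters of $\T^2$. By the pigeonhole principle, $\mu(A')\geq(\delta/(4L))^{2k+4}$.

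Let $x\in A'$. For each level, $\bar x$ is represented by a combination $\xi_n$ of $v_{n-1}$ and $v_n$ with coefficients of modulus at most $\delta/(2L)$. So $x=\exp(\xi_n+s_nZ)o$ with $|\xi_n|_{q_n}\leq\delta/L$. Choose $l\leq L$ with $\|l^2s_n\|\leq\delta$ for all the levels. Then $D_lx\in A$. Thus $A'\subset\bigcup_{l\leq L}D_l^{-1}A$, and
\[
\mu(A)\geq\mu(A')/L\gtrsim T^{-C'/J},
\]
where $C'$ depends only on $k$. It is enough to take $J>C'/\epsilon$ and $T$ large.
\end{proof}

\subsection{The example}

Recall that $\omega$ has \emph{Roth type} if $\log q_{n+1}/\log q_n\to1$. In this case $X$ is Diophantine with any exponent greater than 1.

\begin{thm}\label{slow}
There are a number $\omega$ of Roth type and a smooth mixing time change of the nilflow of $X=(1,\omega)$ with the following property. For some smooth functions $F,F'$,
\[
\limsup_{t\to+\infty}\,t^c\,|\Cor_t(F,F')|=\infty\qquad\hbox{for all }c>0.
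\]
\end{thm}

\begin{proof}
By Lemma \ref{cob} and continuity we can choose $g\in\E_1$ such that $\Var(g)>0$ for all $\omega$ in an interval. For $j\geq2$ take $k_j$ with $(1+1/j)^{k_j}>j$. Take $T_1$ large and, inductively, a dyadic $T_j\geq T_0(k_j,1/j)$ with $T_j^{1/j}>T_{j-1}$.

We now choose the continued fraction of $\omega$. While $q_n\leq T_1$ we copy that of a fixed irrational in the interior of the interval, so that $\omega$ lies in the interval. If $T_{j-1}<q_n\leq T_j$ we let the next partial quotient be $\lceil q_n^{1/j}\rceil$. Then $\omega$ has Roth type, and at most $k_j$ denominators lie in $[T_j^{1/j},T_j]$.

Let $\alpha=1+b\operatorname{Re}f$ with $b>0$ small. Its component in $\E_1$ is $bg/2$, so $\Var(Z\alpha)>0$. By Lemma \ref{cob} and Theorem \ref{mix3} the time change is mixing.

Arguing by contradiction, suppose that each pair of smooth functions has correlations $O(t^{-c})$ for some $c>0$. The closed sets $\{(F,F'):|\Cor_t(F,F')|\leq nt^{-1/n}\hbox{ for all }t\geq1\}$ then cover $C^\infty(M)^2$. By Baire's theorem and bilinearity there are $s\in\N$ and $c>0$ such that
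\begin{equation}\label{assume}
|\Cor_t(F,F')|\lesssim t^{-c}\|F\|_{C^s}\|F'\|_{C^s}.
\end{equation}

Fix $\epsilon\in(0,\gamma/3)$ and let $T=T_j$ with $j$ large. By Proposition \ref{flat}, the set $A=\{|U_T|\leq T^{2\epsilon}\}$ has measure at least $T^{-\epsilon}$. Consider its images at the times $iT^{\gamma/2}$, $1\leq i\leq\lceil2T^\epsilon\rceil$. By the Cauchy--Schwarz inequality two of them meet in measure at least $T^{-2\epsilon}/2$. So there is $t\in[T^{\gamma/2},T^\gamma]$ with $\mu(A\cap\phi_{-t}A)\geq T^{-2\epsilon}/2$.

For $x$ in this intersection, (\ref{almost2}) gives $|S_t\alpha(x)-t|\lesssim T^{2\epsilon}$. Hence $|\tau_t(x)-t|\lesssim T^{2\epsilon}$, and
\[
\pi(x)=\overline{\tphi_tx}-\bar x-tX=(\tau_t(x)-t)X\in\T^2
\]
lies in a fixed segment of length $O(T^{2\epsilon})$. Take a smooth $\chi\geq0$ on $\T^2$ that equals 1 on this segment, with $\int\chi\lesssim T^{-3\epsilon}$ and $\|\chi\|_{C^n}\lesssim T^{5\epsilon n}$. It is obtained by mollifying the indicator of the $T^{-5\epsilon}$-neighborhood of the segment.

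Expand $\chi$ in Fourier series. For $z\neq0$ the functions $e(\pm z\cdot\bar x)$ have zero $\nu$-mean, because $\alpha-1\in\E$. Applying (\ref{assume}) to them we obtain
\[
T^{-2\epsilon}\lesssim\int\chi\circ\pi\,d\nu\lesssim T^{-3\epsilon}+T^{5\epsilon(2s+3)-c\gamma/2}.
\]
If $\epsilon$ is small this is false for large $j$.
\end{proof}

\begin{rmk}
The function $\alpha$ has infinitely many components $\alpha_k$, and (\ref{rich}) needs all of them. So the example says nothing about time changes that are trigonometric polynomials along the center, like those in the dense class of \cite{AFU}.
\end{rmk}

\section{A nilflow without mixing time changes}\label{secFive}

In dimension three the scales $q_n$, where the lattice has no short vector, are always available. In dimension five a Diophantine flow may have short vectors at all scales. The construction is in the spirit of Khintchine's singular vectors. Let $d=2$, let $B$ be the standard form with $B(e_1,e_2)=B(e_3,e_4)=1$, and take any admissible $Q$.

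\begin{lem}\label{singular}
There is a Diophantine $X\in\R^4$ such that $\ell(h)\lesssim h^{-1/3}$ for $h\geq1$, in any frame starting with $X$.
\end{lem}

\begin{proof}
Let $N_0$ be a large integer and $N_{n+1}=N_n^6$. We construct integer vectors $v_n$ such that $v_{n-2},v_{n-1},v_n$ are linearly independent, $B(v_{n-1},v_n)=0$ and $B(v_{n-2},v_n)\neq0$. Start with $v_{-2}=e_2$, $v_{-1}=e_3$ and $v_0=N_0e_1$.

The $B$-orthogonal hyperplane $v_n^\perp$ differs from $v_{n-1}^\perp$ and from the span of $v_{n-2},v_{n-1},v_n$. It is spanned by integer vectors of size $O(|v_n|)$. One of them, or a sum of two, is a vector $w_n\in v_n^\perp$ outside both of these other hyperplanes. Put $v_{n+1}=N_n^5v_n+w_n$. The three properties persist, and any four consecutive $v_n$ are linearly independent.

We have $v_{n+1}/N_{n+1}=v_n/N_n+w_n/N_{n+1}$. So $|v_n|,|w_n|\lesssim N_n$ with absolute constants, and $v_n/N_n$ converges to
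\[
X=\frac{v_n}{N_n}+\sum_{j\geq n}\frac{w_j}{N_{j+1}} .
\]
Since $B(v_n,w_n)=0$, we get
\[
|v_n-N_nX|\lesssim N_n^{-4},\qquad|B(X,v_n)|\lesssim N_{n+1}^{-4}.
\]
In a frame, the coordinate of $v_n$ along $X$ is $O(N_n)$. Those along $Y_1,Y_2$ are $O(N_n^{-4})$, and the one along $W$ is $B(X,v_n)$. Hence $|v_n|_h\lesssim h^{-1/3}$ for $N_n^2\leq h\leq N_{n+1}^2$.

Finally, let $z\in\Z^4\setminus\{0\}$ and let $j\geq0$ be minimal with $N_j\geq|z|$. There is $n\in[j,j+3]$ with $z\cdot v_n\neq0$. Then
\[
|z\cdot X|\geq N_n^{-1}-O(N_n^{-4})\geq(2N_n)^{-1}.
\]
As $N_n\lesssim|z|^{6^4}$, the vector $X$ is Diophantine.
\end{proof}

\begin{thm}\label{five}
There is a Diophantine nilflow on a five-dimensional Heisenberg nilmanifold all of whose smooth time changes are measurably trivial. In particular none of them is weakly mixing.
\end{thm}

\begin{proof}
Take $X$ from Lemma \ref{singular} and let $f\in\E$. For each large dyadic $h$ choose $v\neq0$ in $\Z^4$ with $|v|_h\lesssim h^{-1/3}$. The function $\theta_v$ is uniformly distributed in $\R/\Z$. So, outside a set of measure $O(h^{-1/6})$, we have $\|k\theta_v(x)\|\geq h^{-1/6}k^{-2}$ for all $k\neq0$. At such a point, Lemma \ref{short} with $J=12$ and the first bound of Lemma \ref{window} give
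\[
|I_h[\beta,f](x)|\lesssim\sum_{k\neq0}h^2k^{24}\cdot h^{-4}\cdot h\|f_k\|_{C^{12}}\lesssim h^{-1}.
\]
By the Borel--Cantelli lemma and (\ref{trunc}), $u_T[f]$ converges almost everywhere along dyadic $T$ to a function $u$. By (\ref{almost}), for each $t$ we have $u\circ\phi_t-u=S_tf$ almost everywhere.

Apply this to $f=\alpha-\alpha_0$. Since $X$ is Diophantine, $\alpha_0-1$ is the derivative along $X$ of a smooth function on $\T^4$. So the time change is measurably trivial.
\end{proof}

\begin{rmk}
By Lemma \ref{cob}, the non-trivial time changes of this flow form an open and dense set. For them $S_t\alpha-t$ has $L^2$ norm of order $t^{1/2}$, but it stays bounded in measure. So measurable solutions of the cohomological equation need not be smooth, in contrast with the cocycle effectiveness theorem of \cite{AFU} in dimension three.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{A} A. Artigue, \emph{Kinematic expansive flows}, Ergodic Theory Dynam. Systems 36 (2016); arXiv:1404.0599.

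\bibitem{AGH} L. Auslander, L. Green and F. Hahn, \emph{Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton, 1963.

\bibitem{AFRU} A. Avila, G. Forni, D. Ravotti and C. Ulcigrai, \emph{Mixing for smooth time-changes of general nilflows}, Adv. Math. 385 (2021); arXiv:1905.11628.

\bibitem{AFU} A. Avila, G. Forni and C. Ulcigrai, \emph{Mixing for time-changes of Heisenberg nilflows}, J. Differential Geom. 89 (2011), 369--410.

\bibitem{CM} F. Cellarosi and J. Marklof, \emph{Quadratic Weyl sums, automorphic functions and invariance principles}, Proc. London Math. Soc. 113 (2016).

\bibitem{CF} S. Cosentino and L. Flaminio, \emph{Equidistribution for higher-rank Abelian actions on Heisenberg nilmanifolds}, J. Mod. Dyn. 9 (2015).

\bibitem{FF1} L. Flaminio and G. Forni, \emph{Equidistribution of nilflows and applications to theta sums}, Ergodic Theory Dynam. Systems 26 (2006).

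\bibitem{FF2} L. Flaminio and G. Forni, \emph{On the cohomological equation for nilflows}, J. Mod. Dyn. 1 (2007).

\bibitem{FK} G. Forni and A. Kanigowski, \emph{Time-changes of Heisenberg nilflows}, Ast\'erisque 416 (2020); arXiv:1711.05543.

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.

\bibitem{GT2} B. Green and T. Tao, \emph{New bounds for Szemer\'edi's theorem, II: a new bound for $r_4(N)$}, in Analytic number theory, Cambridge Univ. Press, 2009.

\bibitem{Ma} B. Marcus, \emph{Ergodic properties of horocycle flows for surfaces of negative curvature}, Ann. of Math. 105 (1977), 81--105.

\bibitem{S} W. M. Schmidt, \emph{Small fractional parts of polynomials}, CBMS Regional Conf. Ser. in Math. 32, Amer. Math. Soc., 1977.

\end{thebibliography}

\end{document}
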